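\documentclass[a4paper,12pt]{amsart}
\usepackage{times,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prg}[thm]{}

\newcommand{\ph}{\varphi}
\newcommand{\w}{\widetilde}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\Lo}{\operatorname{Locus}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ev}{\operatorname{ev}}

\title{Contractions of Fano manifolds onto surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth, complex Fano variety of any dimension, and $X\to S$ a surjective morphism with connected fibers onto a normal projective surface. We show that $S$ is either a smooth del Pezzo surface, or the cone over a rational normal curve. In particular $-K_S$ is always ample, and $S$ is smooth as soon as $\rho_S\geq 2$.

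Singular targets do exist: the quadric cone occurs exactly when $\dim X\geq 4$. This determines all the Gorenstein targets. Cones of degree at least $3$ are excluded for $\rho_X\leq 3$, and left open in general.
\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $X$ be a smooth, complex Fano variety, and $\rho_X$ its Picard number. A \emph{contraction} of $X$ is a surjective morphism $f\colon X\to Y$ with connected fibers, with $Y$ normal and projective. A basic problem is to understand which varieties $Y$ arise in this way, and in particular how far $Y$ is from being smooth and Fano.

The target is Fano if $f$ is a smooth morphism \cite{KMM}, or a conic bundle on a $3$-fold \cite{MM}, but in higher dimension this fails already for conic bundles \cite{wis}. In general one only knows that $Y$ is log Fano \cite{PS,FG}. When the target is a surface, Casagrande has proved the following.

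\begin{thm}[\cite{qe}, Th.~1.1; \cite{codim}]\label{known}
Let $X$ be a smooth Fano variety and $f\colon X\to S$ a contraction onto a surface. Then $\rho_S\leq 9$. If $f$ is quasi-elementary, then $S$ is a smooth del Pezzo surface.
\end{thm}

Here \emph{quasi-elementary} means that the classes of curves in a general fiber span the kernel of $f_*$; then no divisor is sent to a point. The smoothness of $S$ for elementary $f$ goes back to \cite{ABW}, and for $\dim X=4$ more results can be found in \cite{fibrations,towards}. For an arbitrary $f$, as far as we know it was open whether $S$ has to be smooth, and whether $-K_S$ has to be ample. We answer both questions, with no assumption on $f$ or on $\dim X$.

\medskip

\noindent{\bf The possible targets.} We denote by $\pr(1,1,m)\subset\pr^{m+1}$ the cone over a rational normal curve of degree $m$.

\begin{thm}\label{main}
Let $X$ be a smooth Fano variety and $f\colon X\to S$ a contraction onto a surface. Then one of the following holds:
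\begin{enumerate}[$(i)$]
\item $S$ is a smooth del Pezzo surface;
\item $S\cong\pr(1,1,m)$ with $m\geq 2$.
\end{enumerate}
In case $(ii)$, $X$ has a small elementary contraction, $\dim X\geq 4$, and $\rho_X\geq 3$; moreover $m=2$ if $\rho_X=3$.
\end{thm}

\begin{corollary}
In the setting of Th.~\ref{main}, $-K_S$ is ample and $S$ has at most one singular point. If $\rho_S\geq 2$, then $S$ is smooth.
\end{corollary}

\noindent{\bf A singular example.} Every smooth del Pezzo surface is a target, as one sees by taking products. Case $(ii)$ happens too.

\begin{proposition}\label{example}
For every $n\geq 4$ there is a smooth Fano variety $X$, with $\dim X=n$ and $\rho_X=3$, having a contraction onto $\pr(1,1,2)$.
\end{proposition}

\begin{corollary}
A normal Gorenstein surface is the target of a contraction of a smooth Fano variety if and only if it is a smooth del Pezzo surface or the quadric cone.
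\end{corollary}

The one point that we do not settle is whether $\pr(1,1,m)$ occurs for some $m\geq 3$, see Question \ref{Q}.

\medskip

\noindent{\bf Techniques and strategy of proof.} The main tool comes from Casagrande's work on the Lefschetz defect \cite{curve,codim}. In a $K$-negative Mori program starting from a smooth Fano variety, a birational ray with one-dimensional fibers typically avoids everything that has been modified before. Its locus is then a smooth $\pr^1$-bundle, which is already present in $X$.

We run such programs relatively to $S$, and combine them with a topological argument. This gives a smoothness criterion (Cor.~\ref{criterion}): if a divisor of $X$ lies over a curve $C\subset S$, and is swept out by a complete family of rational curves that dominate $C$, then $S$ is smooth along $C$.

If $S$ is singular, we modify $X$ so that it maps to a surface $\w{S}$ having one exceptional curve over each singular point of $S$. The criterion forces $\w{S}$ to have Picard number two and a fibration onto $\pr^1$. Then we produce curves of anticanonical degree one over the fibers, and use them to identify $\w{S}$ with a Hirzebruch surface $\F_m$. Finally we show that $X$ never has a contraction onto $\F_m$ for $m\geq 2$, and this settles the case of a smooth target.

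\medskip

\noindent{\bf Outline of the paper.} Section \ref{prel} collects the results that we need on Mori programs. The smoothness criterion is proved in Section \ref{seccrit}, and applied to singular targets in Section \ref{secsing}. In Section \ref{seccone} we study contractions onto cones and prove Th.~\ref{main}. Section \ref{secex} contains the construction for Prop.~\ref{example}.

\section{Preliminaries}\label{prel}
\subsection{Notations}
All varieties are complex. A normal projective variety $Y$ is \emph{log Fano} if $(Y,\Theta)$ is klt and $-(K_Y+\Theta)$ is ample for some effective $\Q$-divisor $\Theta$. In this case the cone of curves $\NE(Y)$ is rational polyhedral and each of its faces can be contracted; if $Y$ is $\Q$-factorial, it is a Mori dream space \cite[Cor.~1.3.2]{BCHM}. The log Fano property passes to flips, to general fibers of contractions, and to targets of contractions \cite[Lemma 2.8]{PS}. A log Fano surface is rational and $\Q$-factorial.

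For a contraction $g$, we write $\NE(g)$ for the face spanned by the contracted curves. For an extremal ray $R$, $\Lo(R)$ is the union of the curves with class in $R$. A \emph{$\pr^1$-bundle} is a smooth projective morphism with fiber $\pr^1$, and a \emph{ruled surface} is a $\pr^1$-bundle over a smooth projective curve.

The \emph{degree} of a curve in a smooth Fano variety $X$ is its anticanonical degree. We use the following facts from \cite[\S II.1, II.2]{kollar}. An irreducible component of $\operatorname{RatCurves}^n(X)$ parametrizing curves of degree $d$ has dimension at least $\dim X+d-3$, and its normalized universal family is a $\pr^1$-bundle. Rational curves of degree one form finitely many families, all complete.

Let us recall three results on $K$-negative contractions.

\begin{thm}[\cite{wis}, Th.~1.2; \cite{AW}, Prop.~4.1]\label{blowup}
Let $\ph$ be a $K$-negative birational contraction of a smooth quasi-projective variety, with fibers of dimension $\leq 1$. Then $\ph$ is the blow-up of a smooth variety along a smooth subvariety of codimension $2$.
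\end{thm}

\begin{lemma}[\cite{ishii}, Lemma 1.1]\label{ishii}
Let $Y$ be a projective variety with terminal singularities, and $\ph$ a $K$-negative birational contraction of $Y$ with fibers of dimension $\leq 1$. If $C$ is an irreducible curve contracted by $\ph$, and $C\not\subset\Sing(Y)$, then $C$ is rational and $-K_Y\cdot C\leq 1$.
\end{lemma}

\begin{thm}[\cite{takayama}, Th.~1.2]\label{takayama}
Let $f\colon X\to S$ be a $K$-negative contraction of a smooth variety, and $U\subset S$ a connected open subset for the analytic topology. Then $f$ induces an isomorphism $\pi_1(f^{-1}(U))\cong\pi_1(U)$.
\end{thm}

\subsection{Mori programs and curves of degree one}
When $\dim X=2$, Th.~\ref{main} is classical. From now on, until the end of Section \ref{seccone}, $X$ is a smooth Fano variety of dimension $n\geq 3$, and $f\colon X\to S$ is a contraction onto a surface. A curve in a variety over $S$ is \emph{vertical} if its image in $S$ is a point.

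What follows is a relative version of \cite[\S 3]{curve} and \cite[\S 2]{codim}.

\begin{prg}\label{program}
Let $D$ be a divisor on $X$. We run a MMP for $-D$ over $S$, with scaling of $-K_X$:
$$X=X_0\dasharrow X_1\dasharrow\cdots\dasharrow X_k.$$
Let $D_i$ be the transform of $D$ in $X_i$, and $R_i$ the extremal ray of $\NE(X_i)$ used at the $i$-th step; it is spanned by vertical curves. We have $D_i\cdot R_i>0$ and $(D_i+\lambda_iK_{X_i})\cdot R_i=0$ for some $\lambda_i>0$, hence $K_{X_i}\cdot R_i<0$. So every $X_i$ is $\Q$-factorial, terminal, and log Fano.

At the end, either $-D_k$ is nef over $S$, and then it is semiample over $S$, or there is a ray $R_k$ of fiber type with the properties above. We call this a {\bf program for $-D$.}

We define closed subsets $Z_i\subset X_i$ as follows. Set $Z_0:=\emptyset$. Then $Z_{i+1}$ is the union of the image of $Z_i\smallsetminus\Lo(R_i)$ with the flipped locus, or with the image of the exceptional divisor, of $X_i\dasharrow X_{i+1}$. We identify $X_i\smallsetminus Z_i$ with an open subset of $X$.

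If $D$ is a prime divisor, then it is never contracted, and $Z_i\subset D_i$ for every $i$. Indeed flipped curves have negative intersection with $D_{i+1}$, while in a divisorial step $D_i$ meets every non-trivial fiber.
\end{prg}

\begin{lemma}[\cite{curve}, Lemma 3.8]\label{degree}
In the setting of \ref{program}, let $C\subset X_i$ be an irreducible curve not contained in $Z_i$, and $C_X\subset X$ its transform. Then
$$-K_{X_i}\cdot C\geq -K_X\cdot C_X\geq 1,$$
and the first inequality is strict if $C\cap Z_i\neq\emptyset$.
\end{lemma}

This is a consequence of the negativity lemma, applied to each $K$-negative step.

\begin{lemma}\label{onedim}
In the setting of \ref{program}, let $R$ be an extremal ray of $\NE(X_i)$ whose contraction is birational, with fibers of dimension $\leq 1$. Suppose that no curve with class in $R$ is contained in $Z_i$.

Then $P:=\Lo(R)$ is a smooth prime divisor, disjoint from $Z_i$, so that $P\subset X$. The contraction makes $P$ a $\pr^1$-bundle, and $P\cdot e=-1$ for a fiber $e$.
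\end{lemma}
\begin{proof}
The ray $R$ is $K$-negative by Lemma \ref{degree}. Every irreducible curve with class in $R$ has anticanonical degree $\leq 1$ by Lemma \ref{ishii}, so it avoids $Z_i$ by Lemma \ref{degree}. Now Th.~\ref{blowup} applies to $X_i\smallsetminus Z_i$.
\end{proof}

\begin{corollary}\label{lifting}
In the setting of \ref{program}, let $g\colon X_i\to T$ be a contraction onto a surface, and $C\subset T$ an irreducible curve with $C^2<0$ and $C\not\subset g(Z_i)$. Then there is a divisor $P\subset X$ as in Lemma \ref{onedim} such that $g(e)=C$ for every fiber $e$ of $P$.
\end{corollary}
\begin{proof}
Since $T$ is log Fano, $C$ is the exceptional locus of a contraction $\tau$ of $T$. Choose an extremal ray $R$ of $\NE(\tau\circ g)$ not contained in $\NE(g)$. Every curve with class in $R$ maps onto $C$. Thus $\Lo(R)\subseteq g^{-1}(C)$, and the non-trivial fibers of the contraction of $R$ are finite over $C$. We conclude by Lemma \ref{onedim}.
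\end{proof}

\section{A smoothness criterion}\label{seccrit}
\noindent In this section we fix a point $p\in S$, and denote by $E_1,\dotsc,E_r$ the prime divisors of $X$ contained in $f^{-1}(p)$, where $r\geq 0$.

\begin{lemma}\label{topology}
Suppose that $E_1,\dotsc,E_r$ are smooth and pairwise disjoint, and that each $E_j$ contains a smooth rational curve $e_j$ with $E_j\cdot e_j=-1$. Then $S$ is smooth at $p$. In particular, if $p$ is singular, then $r\geq 1$.
\end{lemma}
\begin{proof}
Let $U$ be a neighborhood of $p$ homeomorphic to the open cone over the link of $p$. By Th.~\ref{takayama}, $f^{-1}(U)$ is simply connected. Therefore the fundamental group of $X^*:=f^{-1}(U)\smallsetminus\bigcup_jE_j$ is normally generated by small loops around the divisors $E_j$.

Consider the boundary of a thin tubular neighborhood of $E_j$. Its restriction over $e_j$ is a circle bundle with Euler number $-1$, namely a $3$-sphere, and it lies in $X^*$. So the loop around $E_j$ is trivial, and $\pi_1(X^*)=\{1\}$.

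The other components of $f^{-1}(p)$ have codimension $\geq 2$, hence $f^{-1}(U\smallsetminus\{p\})$ is simply connected too. Since $f$ is proper with connected fibers, the same holds for $U\smallsetminus\{p\}$. By Mumford's theorem \cite{mumford}, a normal surface is smooth at a point with simply connected link.
\end{proof}

\begin{proposition}\label{trivial}
Let $G\subset X$ be a prime divisor such that $f(G)$ is a curve containing $p$. Suppose that $E_j\cdot C=0$ for every $j$ and every vertical curve $C\subset G$. Then $S$ is smooth at $p$.
\end{proposition}
\begin{proof}
We run a program for $-G$. Since $G$ misses the general fiber of $f$, no ray of fiber type can appear, so $-G_k$ is nef over $S$. Thus every irreducible vertical curve which meets $G_k$ is contained in $G_k$. The fiber of $X_k\to S$ over $p$ is connected and meets $G_k$, hence it is contained in $G_k$. It follows that {\em every $E_j$ is contracted by the program.}

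We still write $E_j$ for the transforms of $E_j$, and prove by induction on $i$ that:
\begin{quote}
$(*_i)$\quad if $E_j$ is still a divisor in $X_i$, then $E_j\cdot C=0$ for every vertical curve $C\subset G_i$.
\end{quote}
For $i=0$ this is the assumption. Suppose that $(*_i)$ holds, and let $\ph$ be the contraction of $R_i$. There are two cases.

$(a)$ The ray $R_i$ contains the class of a curve in $G_i$. Then $E_j\cdot R_i=0$ for every $j$. So no $E_j$ is contracted in this step, and on both $X_i$ and $X_{i+1}$ the divisor $E_j$ is the pullback of the $\Q$-Cartier divisor $\ph_*E_j$. Moreover $G_i$ and $G_{i+1}$ have the same image in the target of $\ph$, and $\ph_*E_j$ is trivial on the vertical curves of this image. We get $(*_{i+1})$.

$(b)$ No curve in $G_i$ has class in $R_i$. As $G_i\cdot R_i>0$, the fibers of $\ph$ have dimension $\leq 1$. Since $Z_i\subset G_i$, Lemma \ref{onedim} applies; let $P$ and $e$ be as in that lemma. For $E_j\neq P$ we have
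$$\ph^*\ph_*E_j=E_j+(E_j\cdot e)P.$$
If $P$ is among $E_1,\dotsc,E_r$, both summands are trivial on the vertical curves of $G_i$. Otherwise the general $e$ does not lie over $p$, and $E_j\cdot e=0$. In either case we get $(*_{i+1})$, because $G_{i+1}=\ph(G_i)$.

We conclude that every $E_j$ is contracted in a step of type $(b)$. By Lemma \ref{onedim}, $E_j\subset X$ is a smooth $\pr^1$-bundle with $E_j\cdot e=-1$. It is also disjoint from the divisors contracted earlier, as these lie outside the open subset $X_i\smallsetminus Z_i$ of $X$. The statement follows from Lemma \ref{topology}.
\end{proof}

\begin{remark}\label{ruled}
Let $\Sigma$ be a ruled surface, and $\psi$ a morphism from $\Sigma$ onto a curve. Since $\rho_\Sigma=2$, every curve contracted by $\psi$ is numerically proportional to a general fiber of $\psi$. In particular it has self-intersection zero.
\end{remark}

\begin{corollary}\label{criterion}
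Let $\U\to V$ be a $\pr^1$-bundle over an irreducible projective variety, and $\ev\colon\U\to X$ a morphism whose image is a divisor $G$. Suppose that $f(G)$ is a curve, and that $f\circ\ev$ is not constant on the fibers of $\U\to V$. Then $S$ is smooth along $f(G)$.
\end{corollary}
\begin{proof}
Take $p\in f(G)$, and let $C\subset G$ be an irreducible vertical curve. Choose an irreducible curve $\w{C}\subset\U$ with image $C$. It is not a fiber of $\U\to V$. Let $\Sigma$ be the pullback of $\U$ to the normalization of the image of $\w{C}$ in $V$.

By Rem.~\ref{ruled}, the transform of $\w{C}$ in $\Sigma$ is numerically proportional to a general fiber of $\Sigma\to f(G)$. The image in $X$ of such a fiber is disjoint from $f^{-1}(p)$. Hence $E_j\cdot C=0$ for every $j$, and we apply Prop.~\ref{trivial}.
\end{proof}

\section{The case of a singular target}\label{secsing}
\noindent This section is devoted to the proof of the following.

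\begin{thm}\label{cone}
If $S$ is singular, then $S\cong\pr(1,1,m)$ for some $m\geq 2$.
\end{thm}

\begin{prg}\label{setting}
Assume that $S$ is singular. By Lemma \ref{topology}, for every $p\in\Sing(S)$ we can choose a prime divisor $E_p\subset f^{-1}(p)$. Set $D:=\sum_pE_p$, and run a program for $-D$.

Every curve in every ray of the program meets the transform of $D$, so it lies over a singular point of $S$. Hence no ray is of fiber type. The $E_p$ lie over distinct points, so each ray is positive on exactly one of them and trivial on the others; in particular no $E_p$ is contracted.

Write $X'$, $D'$, $Z$ for $X_k$, $D_k$, $Z_k$, and note that $Z$ lies over $\Sing(S)$. The divisor $-D'$ is semiample over $S$, and gives a factorization in contractions
$$X'\stackrel{g}{\longrightarrow}\w{S}\stackrel{\pi}{\longrightarrow}S.$$
Here $\pi$ is an isomorphism over the smooth locus of $S$, and $D'=g^*\Theta$ where $\Theta$ is an effective $\Q$-divisor with $-\Theta$ $\pi$-ample. The support of $\Theta$ is then the whole exceptional locus of $\pi$. Since $E_p$ is irreducible, $\Gamma_p:=\pi^{-1}(p)$ is an irreducible curve for every $p\in\Sing(S)$. The surface $\w{S}$ is log Fano, and
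$$\rho_{\w{S}}=\rho_S+\#\Sing(S)\geq 2.$$
\end{prg}

\begin{lemma}\label{fibration}
We have $\rho_S=1$, $S$ has a unique singular point $p$, and there is a contraction $\beta\colon\w{S}\to\pr^1$ with $\beta(\Gamma_p)=\pr^1$.
\end{lemma}
\begin{proof}
Fix $p\in\Sing(S)$, and choose an extremal ray of $\NE(\w{S})$ on which $\Gamma_p$ is positive. Suppose that it is spanned by an irreducible curve $C$ with $C^2<0$. Since $\Gamma_p\cdot C>0$, $C$ is not $\pi$-exceptional. Hence $\pi(C)$ is a curve through $p$, and $C\not\subset g(Z)$.

By Cor.~\ref{lifting}, $X$ contains a divisor which is a $\pr^1$-bundle, and whose fibers map onto $\pi(C)$. Then $S$ is smooth at $p$ by Cor.~\ref{criterion}, a contradiction.

Therefore the ray is of fiber type. As $\rho_{\w{S}}\geq 2$, its contraction has target $\pr^1$, and $\rho_{\w{S}}=2$.
\end{proof}

We set $\Gamma:=\Gamma_p$. Since $\rho_{\w{S}}=2$, every fiber of $\beta$ is irreducible. The general one is $\pr^1$, because $-K_{\w{S}}$ is big.

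\begin{lemma}\label{lines}
Let $F$ be a general fiber of $\beta$. Then $X$ contains a rational curve of degree one whose image in $S$ is $\pi(F)$.
\end{lemma}
\begin{proof}
Set $Y:=g^{-1}(F)$. This is a general fiber of $\beta\circ g$. So it is terminal and log Fano, it is smooth outside $Z$, and $K_Y=(K_{X'})_{|Y}$.

Let $R$ be an extremal ray of $\NE(Y)$ not contracted by $g$, and $\ph$ its contraction. Every curve with class in $R$ maps onto $F$, and in particular is not contained in $Z$. Thus the fibers of $\ph$ have dimension $\leq 1$, and $R$ is $K$-negative by Lemma \ref{degree}. If $\ph$ is birational, the statement follows from Lemmas \ref{ishii} and \ref{degree}.

Suppose that $\ph$ is of fiber type. Its general fiber is a smooth rational curve of anticanonical degree $2$. Consider the closure, in the Chow variety of $Y$, of the family of general fibers. Its cycles cover $Y$, and their components are rational curves with class in $R$.

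If some cycle is not integral, or meets $Z$, then by Lemma \ref{degree} the transform in $X$ of one of its components has degree one, and we are done. Otherwise $Y\cap Z=\emptyset$. Then $Y$ is a divisor in $X$, swept out by a complete family of integral rational curves which map onto $\pi(F)$. Since $p\in\pi(F)$, this contradicts Cor.~\ref{criterion}.
\end{proof}

\begin{prg}\label{cover}
There are a ruled surface $\Sigma\to T$, a finite morphism $T\to\pr^1$, and a finite surjective morphism $h\colon\Sigma\to\w{S}$ over $\pr^1$.

Indeed the rational curves of degree one in $X$ form finitely many complete families. By Lemma \ref{lines}, we can find a ruled surface $\Sigma\to T$ with a morphism to $X$, and a non-constant map $\theta\colon T\to\pr^1$, such that for general $t\in T$ the fiber $\Sigma_t$ maps onto $\pi(\beta^{-1}(\theta(t)))$. The induced morphism $\Sigma\to S\times\pr^1$ has the same image as $(\pi,\beta)$. Moreover $\w{S}$ is the normalization of this image, so we get a surjective morphism $h$. It is finite because $\rho_\Sigma=\rho_{\w{S}}=2$.
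\end{prg}

\begin{prg}\label{section}
The curve $\Gamma$ is a section of $\beta$.

Indeed every component of $h^{-1}(\Gamma)$ is contracted by the generically finite map $\pi\circ h$, hence it has negative self-intersection. A ruled surface contains at most one such curve, and this is a section. Thus a general fiber of $\beta$ meets $\Gamma$ in a single point.
\end{prg}

\begin{proof}[Proof of Th.~\ref{cone}]
Let us show that $\w{S}$ is smooth. Suppose that it has a singular point $c$. Then $c\in\Gamma$. Write the fiber of $\beta$ through $c$ as $bF_0$, with $F_0$ integral. By \ref{section} we have $F_0\cap\Gamma=\{c\}$, so $\w{S}$ is smooth along $F_0\smallsetminus\{c\}$.

On the minimal resolution of $\w{S}$ this fiber becomes a reducible tree of smooth rational curves, and the exceptional locus over $c$ is connected. Hence $F_0\smallsetminus\{c\}\cong\mathbb{A}^1$. Moreover the transform of $F_0$ is the only $(-1)$-curve in the tree. In a reducible fiber of a fibration in rational curves, a $(-1)$-curve of multiplicity one is never the only $(-1)$-curve. Thus $b\geq 2$.

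Let $U\subset\pr^1$ be a small disc with a coordinate $t$ centered at $\beta(c)$. Let $S^{\sharp}$ be the normalization of the base change of $\beta^{-1}(U)$ by $t=u^b$; it is an irreducible surface. The map $S^{\sharp}\to\beta^{-1}(U)$ is \'etale of degree $b$ away from $c$. Since $\mathbb{A}^1$ is simply connected, the central fiber of $S^{\sharp}$ has $b$ irreducible components.

On the other hand, let $U'\subset T$ be a connected component of the inverse image of $U$. It is a disc, with a coordinate $v$ such that $t=v^a$. Let $\Sigma'$ be the restriction of $\Sigma$ to $U'$. Its central fiber is reduced and maps onto $F_0$, so $b$ divides $a$. Therefore $h$ induces a finite surjective map $\Sigma'\to S^{\sharp}$, and the central fiber of $S^{\sharp}$ is irreducible. This is a contradiction.

So $\w{S}$ is a smooth rational surface with $\rho_{\w{S}}=2$. Then $\w{S}\cong\F_m$ and $\Gamma$ is the negative section; finally $m\geq 2$ because $p$ is singular.
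\end{proof}

\section{Contractions onto cones}\label{seccone}

\begin{prg}\label{conesetting}
Here we assume that $S=\pr(1,1,m)\subset\pr^{m+1}$ with $m\geq 2$. Let $p$ be the vertex, and $H$ the pullback to $X$ of the hyperplane class. The lines in $S$ are the rulings, and they are parametrized by $\pr^1$. For a general ruling $\ell$ we have
$$H\sim f^*(m\ell)=mM+\Delta,$$
where $M$ is a prime divisor with $f(M)=\ell$, and $\Delta$ is an effective divisor which does not depend on $\ell$. The components of $\Delta$ are the prime divisors contained in $f^{-1}(p)$. The divisor $M$ moves in a pencil, whose base locus $B\subset f^{-1}(p)$ has codimension at least $2$.
\end{prg}

\begin{lemma}\label{G}
There is a prime divisor $G\subset X$, with $f(G)=S$, covered by curves $\gamma$ which map isomorphically onto rulings, and such that
$$-K_X\cdot\gamma=1,\qquad M\cdot\gamma=0,\qquad\Delta\cdot\gamma=1.$$
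Moreover $G\cap B=\emptyset$, and the scheme $\Delta$ is smooth at every point of $\Delta\cap G$.
\end{lemma}
\begin{proof}
Let $\ell$ be a general ruling. The general fiber of $f$ is Fano, hence rationally connected. By \cite{GHS} there are curves in $X$ mapping isomorphically onto $\ell$; choose one of minimal degree $d$. Let $V$ be an irreducible component of $\operatorname{RatCurves}^n(X)$ containing it.

The curves of $V$ have intersection one with $H$, so they map isomorphically onto rulings, and we get a morphism $V\to\pr^1$. Let $V_\ell$ be an irreducible component of the fiber over $\ell$. Then $\dim V_\ell\geq n+d-4$. Moreover $V_\ell$ is complete: a non-integral limit cycle would have a component of degree $<d$ mapping isomorphically onto $\ell$.

Let $\U_\ell\to V_\ell$ be the universal $\pr^1$-bundle. We claim that $\ev\colon\U_\ell\to X$ is finite. Suppose that $\ev$ contracts a curve, and consider the ruled surface $\Sigma$ over the normalization of its image in $V_\ell$. The map $\Sigma\to X$ is generically finite, so the contracted curve has negative self-intersection. This contradicts Rem.~\ref{ruled}, applied to $\Sigma\to\ell$.

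The image of $\U_\ell$ is contained in $f^{-1}(\ell)$. It is not a divisor, by Cor.~\ref{criterion}. Hence $\dim V_\ell\leq n-3$, which gives $d=1$.

So $V$ is complete, and the argument above applies to every fiber of $V\to\pr^1$. As $\dim V\geq n-2$, we see that $\dim V=n-2$, that $V$ dominates $\pr^1$, and that its curves sweep out a prime divisor $G$ with $f(G)=S$.

Let $\gamma$ be any curve of $V$, and choose $M$ over a ruling different from $f(\gamma)$. In the equality $1=mM\cdot\gamma+\Delta\cdot\gamma$ both intersection numbers are non-negative integers. Since $m\geq 2$, we get $M\cdot\gamma=0$ and $\Delta\cdot\gamma=1$. Therefore $\gamma\cap M=\emptyset$, and $\Delta$ is smooth at the point $\gamma\cap\Delta$.
\end{proof}

\begin{lemma}\label{reduced}
The divisor $\Delta$ is reduced.
\end{lemma}
\begin{proof}
Suppose that $E$ is a component of $\Delta$ of multiplicity $\mu\geq 2$. By Lemma \ref{G} we have $E\cap G=\emptyset$. We run a program for $-G$; it ends with a ray of fiber type, because $f(G)=S$ and $n\geq 3$.

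Let $i$ be the first index such that $\Lo(R_i)$ meets the transform of $E$. The map $X\dasharrow X_i$ is an isomorphism around $E$, so $E\cap G_i=\emptyset$.

Every curve with class in $R_i$ meets $G_i$, hence it is not contained in $E$. This gives $E\cdot R_i>0$. Then every such curve meets $E$, so it lies over $p$ and is not contained in $G_i$. It follows that the contraction of $R_i$ is birational, with fibers of dimension $\leq 1$.

By Lemma \ref{onedim}, $P:=\Lo(R_i)\subset X$ is a $\pr^1$-bundle with $P\cdot e=-1$. It is a component of $\Delta$ and it meets $G$, so it has multiplicity one in $\Delta$. Thus $\Delta\cdot e\geq\mu-1>0$. On the other hand $M\cdot e\geq 0$ because $M\neq P$. This contradicts $H\cdot e=0$.
\end{proof}

\begin{proposition}\label{nolift}
The contraction $f$ does not factor through the resolution $\F_m\to S$.
\end{proposition}
\begin{proof}
Suppose that it factors through $g\colon X\to\F_m$. Then $\Delta=g^*\Gamma$, where $\Gamma$ is the negative section. By Cor.~\ref{lifting} (with $X_i=X$) there are a component $P$ of $\Delta$, and curves $e$ covering $P$, with $P\cdot e=-1$ and $g(e)=\Gamma$. Since $\Delta$ is reduced, we get
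$$-1\leq\Delta\cdot e=\Gamma\cdot g_*e\leq -m,$$
a contradiction.
\end{proof}

\begin{lemma}\label{small}
There is an extremal ray $R^-$ of $\NE(f)$ with $M\cdot R^-<0$. It is small, and $G\cdot R^-=0$. Moreover $n\geq 4$ and $\rho_X\geq 3$.
\end{lemma}
\begin{proof}
Suppose that $M$ is nef over $S$. Then it is semiample over $S$, and it misses the general fiber of $f$. So there is a factorization $X\to S'\to S$, with $S'\to S$ birational, such that $M$ is the pullback of a $\Q$-divisor supported on the transform of $\ell$ in $S'$.

Since $M\cdot\gamma=0$, the transforms in $S'$ of two general rulings are disjoint. Hence $B=\emptyset$, and $f$ factors through $\F_m\subset S\times\pr^1$. This contradicts Prop.~\ref{nolift}.

Thus $R^-$ exists. Its locus is contained in $B$, so it is small and disjoint from $G$. A smooth $3$-fold has no $K$-negative small extremal ray \cite{mori}, therefore $n\geq 4$. Finally $M$ is trivial on the curves in a general fiber of $f$, so $\NE(f)\neq R^-$ and $\rho_X\geq 3$.
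\end{proof}

\begin{lemma}\label{rho3}
If $\rho_X=3$, then $m=2$.
\end{lemma}
\begin{proof}
The cone $\NE(f)$ has two extremal rays, $R^-$ and $R^+$. A general fiber of $f$ contains a curve on which $M$ is trivial and $G$ is positive. By Lemma \ref{small} this gives $M\cdot R^+>0$ and $G\cdot R^+>0$.

Let $\Phi$ be a non-trivial fiber of the contraction of $R^+$. Since $G\cap B=\emptyset$, the pencil of $M$ defines a finite morphism $\Phi\cap G\to\pr^1$. As $G$ is ample on $\Phi$, we get $\dim\Phi\leq 2$.

Now let $C$ be a rational curve with class in $R^+$, of minimal degree. We have $\Delta\cdot C=-mM\cdot C\leq -m$. Hence $C\subset\Delta$, and $-K_\Delta\cdot C\geq m+1$ by adjunction. Choose $x\in C\cap G$; by Lemma \ref{G} it is a smooth point of $\Delta$.

Since $\Delta$ is a local complete intersection and $C$ meets its smooth locus, the space $\operatorname{Hom}(\pr^1,\Delta)$ has dimension at least $-K_\Delta\cdot C+\dim\Delta$ at the normalization of $C$ \cite[Th.~II.1.3]{kollar}. So $C$ moves in a family of dimension $\geq m-1$ of curves through $x$. By minimality these curves do not split. By bend-and-break they cover a subvariety of dimension $\geq m$, which lies in a fiber of the contraction of $R^+$. Thus $m\leq 2$.
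\end{proof}

\begin{proof}[Proof of Th.~\ref{main}]
If $S$ is singular, the statement follows from Th.~\ref{cone} and Lemmas \ref{small} and \ref{rho3}.

Assume that $S$ is smooth. Let $C\subset S$ be an irreducible curve with $C^2<0$, and $S\to S_1$ its contraction. If $S_1$ were singular, then Th.~\ref{cone} applied to $X\to S_1$ would give $S_1\cong\pr(1,1,m)$ and $S\cong\F_m$ with $m\geq 2$. This is excluded by Prop.~\ref{nolift}. Hence $S_1$ is smooth, and $C$ is a $(-1)$-curve.

Since $-K_S$ is big, it is positive also on the extremal rays of fiber type. The cone $\NE(S)$ is polyhedral, so $-K_S$ is ample.
\end{proof}

\section{Examples}\label{secex}

\begin{proof}[Proof of Prop.~\ref{example}]
Set $W:=\pr_{\pr^{n-2}}(\ol\oplus\ol(1)^{\oplus 2})$. Let $\xi$ be the tautological class, and $\zeta$ the pullback of $\ol_{\pr^{n-2}}(1)$. Both are base point free, they span the nef cone of $W$, and
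$$-K_W=3\xi+(n-3)\zeta.$$
The toric variety $W$ has homogeneous coordinates $z_0,\dotsc,z_{n-2}$ of class $\zeta$, $w$ of class $\xi$, and $x,y$ of class $\xi-\zeta$.

Let $q$ be a nondegenerate quadratic form in the $z_i$'s. Let $h\in H^0(W,2\xi)$ be general; it is a quadratic form in $w$, $xz_i$, $yz_i$. By Bertini, $A:=\{q=h=0\}$ is smooth and irreducible, of codimension $2$. Let $X\to W$ be the blow-up of $A$, with exceptional divisor $G$. Then $X$ is smooth, $\dim X=n$, and $\rho_X=3$.

Consider the sections
$$h,\quad qx^2,\quad qxy,\quad qy^2\quad\in H^0(W,2\xi).$$
Since $h$ contains the monomial $w^2$, it does not vanish at any point of $\{x=y=0\}$. Outside this locus the four sections generate the ideal $(h,q)$. Hence they generate $\mathcal{I}_A\otimes\ol_W(2\xi)$ everywhere, and define a morphism $f\colon X\to\pr^3$ with $H:=f^*\ol_{\pr^3}(1)=2\xi-G$. Its image is contained in a quadric cone $S$.

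We have
$$-K_X=H+\bigl(\xi+(n-3)\zeta\bigr).$$
The first summand is base point free, and positive on the non-trivial fibers of $X\to W$. Since $n\geq 4$, the second one is the pullback of an ample divisor on $W$. Therefore $X$ is Fano.

It remains to look at the fibers. For a general $a\in\mathbb{C}$, the divisor $\{y=ax\}\subset W$ is birational to $\pr^{n-1}$ via $(w:xz_0:\dots:xz_{n-2})$. It maps onto a ruling of $S$, by the pencil of quadrics spanned by $h$ and $qx^2$. The general quadric in this pencil has rank at least $n-1\geq 3$, so it is irreducible. Thus $f(X)=S$ and the general fiber of $f$ is connected. As $S$ is normal, $f$ is a contraction.
\end{proof}

If we take $q$ and $h$ of degree $m\geq 3$ in this construction, we still obtain a smooth variety with a morphism onto $\pr(1,1,m)$. However it is not Fano: a general line in a fiber of $W\to\pr^{n-2}$ over $\{q=0\}$ gives a curve of anticanonical degree $3-m$.

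\begin{question}\label{Q}
Is there a smooth Fano variety with a contraction onto $\pr(1,1,m)$ for some $m\geq 3$?
\end{question}

\noindent By Th.~\ref{main} such a variety must have Picard number at least $4$. We expect the answer to be negative.

\end{document}
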